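\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\sB}{\mathcal B}
\newcommand{\sE}{\mathcal E}
\newcommand{\sK}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\vv}{\mathsf v}
\newcommand{\rr}{\mathsf r}
\newcommand{\LI}{\textrm{\rm LI}(\nu)}

\title{Robust roughness estimates for height functions\\ on non-planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

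\begin{document}
\maketitle

\begin{abstract}
We consider integer-valued height functions with potential $|\nabla\phi|^p$,
$1\le p\le2$, on graphs with a local isoperimetric inequality of dimension
greater than one. This class contains the solid-on-solid and discrete Gaussian
models. We assume no planarity, no periodicity and no bound on the range of the
couplings. We prove that, at every temperature above the roughening threshold,
the variance of the increments grows at least logarithmically, with an explicit
constant that depends only on the isoperimetric exponent. It follows that there
is no rough phase when effective resistances grow sublogarithmically, and in
particular when the degrees are bounded and the local isoperimetric profile is
of larger order than $\sqrt n$. The latter condition is sharp and is met by
recurrent graphs.
\end{abstract}

\tableofcontents

\section{Introduction and Main results}

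\subsection{Introduction}

An integer-valued height function on a graph is a random map $\phi$ from the
vertices to $\Z$, with formal weight
\[
 \exp\Big(-\beta\sum_{\{x,y\}}J(x,y)\,|\phi_x-\phi_y|^p\Big).
\]
The case $p=2$ is the discrete Gaussian model, or integer-valued Gaussian free
field, and $p=1$ is the solid-on-solid model. On $\Z^2$ these models are
localized for large $\beta$. Fr\"ohlich and Spencer \cite{FS81} proved that they
are rough, with logarithmic variance, for small $\beta$. For later work on the
high temperature phase, including several non-planar graphs, see
\cite{AHPS,BPR24,DEG26,EL23,La22}.

The Kosterlitz--Thouless theory \cite{KT73,CW76} makes a prediction that involves
very little geometry. If the heights fluctuate by less than a certain multiple
of the logarithm of the volume, then the integer constraint is a relevant
perturbation and pins the surface. Two statements should therefore hold on
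general graphs. First, a rough surface is logarithmically rough, with a constant
that does not vanish at the transition. Second, if even the real-valued free
field has sublogarithmic fluctuations, then there is no rough phase.

The first statement was proved for square ice in \cite{DHLRR22}, and by Lammers
\cite{La-dich} for a large class of nearest-neighbor potentials on $\Z^2$. These
proofs use crossing estimates for level lines, and hence planarity and lattice
symmetries. The recent preprint \cite{OAI26} obtains the scaling limit in the
entire rough phase for $p=2$ on $\Z^2$, for finite square-symmetric interaction
sets. To our knowledge the statement has remained open for the solid-on-solid
model on slabs, for general couplings of unbounded range, and for general
non-periodic graphs. As for the second statement, van Engelenburg and Lis
\cite{EL23} proved localization at all temperatures on transient graphs, by
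comparison with the real-valued field. On a recurrent graph that comparison
gives no finite bound.

We prove both statements on graphs that satisfy a local isoperimetric
inequality. The proof follows the parity $\sigma_x=(-1)^{\phi_x}$ of the heights
and rests on a comparison between local and nonlocal interactions. A small
increase of $\beta$ pays for a nearest-neighbor Ising coupling of the parities.
That coupling in turn pays for a mean-field interaction on any well-connected
set. The mean-field interaction carries order from one scale to the next, and
the costs are summable over the scales.

Several ingredients are classical. The duplication of variables is due to
Ginibre \cite{Gi70}; it was applied to lattice Gaussians in \cite{FP78,RS17} and
to height functions in \cite{AHPS,EL23}. We use a correlation inequality of
Lebowitz \cite{Le77}, and we read it as a gradient bound, as Lebowitz and Pfister
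\cite{LP81} did for the Ising surface tension. Trading one parameter against
another by comparing derivatives is the method of Aizenman and Grimmett
\cite{AG91}. Isoperimetry enters through the inequality of Leighton and Rao
\cite{LR99}.

\subsection{Main results}

Let $G=(V,E)$ be an infinite connected graph, let $p\in[1,2]$, and let
$J:V\times V\to[0,\infty)$ be a symmetric function such that
\[
 J(x,y)\ge1\quad\text{for }\{x,y\}\in E,
 \qquad\qquad
 \sum_{y\in V}J(x,y)<\infty\quad\text{for }x\in V .
\]
For a finite set $\Lambda\subset V$, we extend each $\phi\in\Z^\Lambda$ by zero
to $V$. For $\beta>0$, let $\la\cdot\ra_{\Lambda,\beta}$ be the expectation under
the probability measure on $\Z^\Lambda$ proportional to
\begin{equation}\label{e:model}
 W_{\Lambda,\beta}(\phi):=
 \exp\Big(-\beta\sum_{\{x,y\}\subset V}J(x,y)|\phi_x-\phi_y|^p\Big).
\end{equation}
The model is \textit{localized} at $\beta$ if
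$\sup_{\Lambda,x}\la\phi_x^2\ra_{\Lambda,\beta}<\infty$. Variances decrease with
$\beta$ and increase with $\Lambda$ (Lemma \ref{l:monotone}). We define the
roughening threshold and the infinite-volume variance of an increment by
\[
 \beta_R:=\inf\{\beta>0:\text{the model is localized at }\beta\},
 \qquad
 \mathsf V_\beta(x,y):=\sup_\Lambda\la(\phi_x-\phi_y)^2\ra_{\Lambda,\beta}.
\]

For a finite set $B\subset V$, let $E(B)$ be the set of edges with both ends in
$B$. Let $e(A,B\setminus A)$ be the number of edges between $A$ and
$B\setminus A$, and put
\[
 \eta(B):=\min\Big\{\frac{e(A,B\setminus A)}{|A|}:
 A\subset B,\ 0<|A|\le\frac{|B|}2\Big\},
 \qquad \min\emptyset:=\infty .
\]

\begin{defn}\label{d:LI}
Let $\nu\in(0,1]$. We say that $G$ satisfies the \textit{local isoperimetric
condition} $\LI$ if there are a constant $\Gamma\ge2$ and a family $\sB$ of
finite non-empty subsets of $V$, called \textit{cells}, with the following
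properties. A cell $B$ is called an \textit{$n$-cell} if $n\le|B|\le\Gamma n$.

\smallskip
\noindent(C1) $\eta(B)\ge\Gamma^{-1}|B|^{\nu-1}$ for every cell $B$.

\noindent(C2) Every vertex belongs to arbitrarily large cells.

\noindent(C3) If $U$ is a cell, $x\in U$ and $1\le n\le|U|$, then there is an
$n$-cell $B$ with $x\in B\subset U$.
\end{defn}

\begin{example}\label{ex:LI}
(i) Let $G=\Z^2\times H$, where $H$ is a finite connected graph. The sets
$Q\times H$, with $Q$ a square, give $\textrm{LI}(1/2)$.

\noindent(ii) Suppose that the degrees of $G$ are at most $\Delta$, and that
\begin{equation}\label{e:Teixeira}
 e(A,B\setminus A)\ge\Phi(|A|)
 \quad\text{for every ball $B$ and every $A\subset B$ with $0<|A|\le|B|/2$.}
\end{equation}
For $\Phi(n)=cn^\nu$ this is the local isoperimetric inequality of dimension
$1/(1-\nu)$ used by Teixeira \cite{Te16}. It implies $\LI$ with the closed balls
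as cells. Only (C3) needs an argument. Given $x\in U=B(z,R)$, let
$x=z_0,z_1,\dots$ follow a geodesic to $z$ and then stay at $z$. The balls
$B(z_j,j)$, $0\le j\le R$, increase from $\{x\}$ to $U$, and their volume grows by
a factor at most $(\Delta+1)^2$ at each step.
\end{example}

Condition $\LI$ is assumed from now on. We measure the roughness at volume $n$ by
\[
 \vv_\beta(n):=\sup\Big\{\frac1{|B|}\sum_{y\in B}\mathsf V_\beta(x,y):
 B\text{ is an $n$-cell},\ x\in B\Big\}.
\]
The first theorem, proved in Section \ref{s:criterion}, says that small
fluctuations at a single scale force localization.

\begin{theo}\label{t:1}
Suppose that $\LI$ holds. For every $\delta>0$ there exists $C>0$, depending only
on $\delta,\nu$ and $\Gamma$, with the following property. If $\beta>0$ and
\begin{equation}\label{e:criterion}
 \vv_\beta(n)\le\frac{\nu\log n-3\log\log n}{3\pi^2}-C
 \qquad\text{for some }n\ge3,
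\end{equation}
then $\sup_{\Lambda,x}\la\phi_x^2\ra_{\Lambda,\beta+\delta}
\le C\exp(\pi^2\vv_\beta(n))$. Consequently,
\begin{equation}\label{e:gap}
 \liminf_{n\to\infty}\frac{\vv_\beta(n)}{\log n}\ge\frac{\nu}{3\pi^2}
 \qquad\text{for every }\beta\in(0,\beta_R).
\end{equation}
\end{theo}

\begin{remark}
(i) On $\Z^2\times H$, with any $p$ and any $J$ as above, \eqref{e:gap} gives
\[
 \sup_{\operatorname{dist}(x,y)\le r}\mathsf V_\beta(x,y)
 \ge\Big(\frac1{3\pi^2}-o(1)\Big)\log r
 \qquad\text{for every }\beta<\beta_R .
\]
The logarithmic order is optimal by Lemma \ref{l:Gaussian}. The constant is a
factor $6$ below the value $2/\pi^2$ predicted at the transition on $\Z^2$.

\noindent(ii) The theorem concerns increments in the infinite-volume limit. We do
not treat the point $\beta=\beta_R$, nor the decay of correlations for
$\beta>\beta_R$. For the models covered by \cite{La-dich,OAI26}, those works give
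more precise information than Theorem \ref{t:1}.
\end{remark}

We turn to the absence of a rough phase. For finitely supported $f:V\to\R$, let
\[
 \sE(f):=\sum_{\{x,y\}\subset V}J(x,y)(f(x)-f(y))^2\ \ \text{if }p=2,
 \qquad
 \sE(f):=\sum_{\{x,y\}\in E}(f(x)-f(y))^2\ \ \text{if }p<2 .
\]
The associated effective resistance is
$R(x,y):=\sup\{(f(x)-f(y))^2:\sE(f)\le1\}$. We put
\[
 \rr(n):=\sup\{R(x,y):x,y\text{ belong to a common $n$-cell}\}.
\]

\begin{defn}
(i) The \textit{super-planar isoperimetric condition} SPI holds if $G$ has
bounded degree and $\eta(B)|B|^{1/2}\to\infty$ as $|B|\to\infty$, uniformly over
cells.

\noindent(ii) The \textit{vanishing Poincar\'e inequality} VPI holds if there is a
non-increasing function $\eps:[1,\infty)\to(0,\infty)$ with $\eps(n)\to0$ such
that, for all cells $B$ and all finitely supported $f$,
\[
 \frac1{|B|}\sum_{x\in B}(f(x)-\overline f_B)^2\le\eps(|B|)\,\sE(f),
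 \qquad \overline f_B:=\frac1{|B|}\sum_{x\in B}f(x).
\]
(iii) The \textit{sublogarithmic resistance condition} SLR holds if
$\liminf_{n\to\infty}\rr(n)/\log n=0$.
\end{defn}

The second theorem is proved in Section \ref{s:all}.

\begin{theo}\label{t:2}
Suppose that $\LI$ holds. Then
\[
 \text{\rm SPI}\ \Rightarrow\ \text{\rm VPI}\ \Rightarrow\ \text{\rm SLR}
 \ \Rightarrow\ \text{the model is localized at every }\beta>0 .
\]
Moreover, if $p=2$, then
$\displaystyle\beta_R\le\frac{3\pi^2}{2\nu}\liminf_{n\to\infty}\frac{\rr(n)}{\log n}$.
\end{theo}

\begin{remark}
(i) If $G$ has bounded degree and satisfies \eqref{e:Teixeira} with $\Phi>0$ and
$\Phi(n)/\sqrt n\to\infty$, then $\textrm{LI}(1/2)$ and SPI hold. So there is no
rough phase on $G$. Example \ref{ex:wedge} shows that SPI is compatible with
recurrence.

\noindent(ii) The three conditions are sharp, in that none of the limits can be
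replaced by a constant bound. For the nearest-neighbor model on $\Z^2$, the
quantities $\eta(B)|B|^{1/2}$, $\eps(n)$ and $\rr(n)/\log n$ are of order one, and
$\beta_R>0$ by \cite{FS81}.

\noindent(iii) For $p=2$, condition VPI may also come from long jumps. For
instance, it holds if $J(x,y)\ge1/(\eps(|B|)|B|^2)$ for all distinct $x,y$ in
every cell $B$.
\end{remark}

Section \ref{s:dup} collects the correlation inequalities. Section
\ref{s:criterion} compares local and mean-field interactions and runs the
induction over scales. Section \ref{s:all} contains the resistance estimates and
the recurrent example.

\smallskip
\noindent\textit{Notation:} For a positive summable function $W$ on $\Z^I$, the
symbols $\la\cdot\ra_W$ and $\Cov_W$ refer to the probability measure
proportional to $W$. The subscript is dropped when $W$ is clear. We write
$\phi(u):=\sum_{i\in I}u_i\phi_i$ for $u\in\R^I$. The constants $C_1,C_2,C_3$ keep
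their values throughout, while $c_1,c_2,\dots$ are local to a proof.

\section{Analysis of the duplicated system}\label{s:dup}

\subsection{Correlation inequalities}

Let $I$ be a finite set. For $\phi,\phi'\in\Z^I$, put $a:=\phi+\phi'$ and
$b:=\phi-\phi'$. This is a bijection onto the pairs $(a,b)$ whose two members lie
in the same coset of $2\Z^I$ in $\Z^I$. Let $\sK$ be the set of real functions of
$(\phi,\phi')$ which, as functions of $(a,b)$, are symmetric positive
semidefinite kernels on each coset.

The set $\sK$ is a convex cone that contains $1$ and is closed under pointwise
limits. It is closed under products by Schur's theorem. Hence it is closed under
composition with entire functions having non-negative Taylor coefficients.
Exhausting each coset by finite sets shows that
\begin{equation}\label{e:positive}
 \sum_{\phi,\phi'}K(\phi,\phi')\ge0
 \qquad\text{for every absolutely summable }K\in\sK .
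\end{equation}

For $F:\Z^I\to\R$, write $F:=F(\phi)$, $F':=F(\phi')$ and $F^\pm:=F'\pm F$. A
function $W>0$ is \textit{admissible} if $WW'\in\sK$. A \textit{Ginibre weight} is
an admissible function that decays at least exponentially at infinity. A
\textit{sign} is a function of the form $\chi(\phi)=(-1)^{\phi(u)}$ with
$u\in\Z^I$. Products of signs are signs.

\begin{lemma}\label{l:cone}
Let $\chi$ be a sign, $\Sigma$ a finite sum of signs, $u\in\R^I$, $q\in[1,2]$ and
$c\ge0$.

\noindent{\rm(i)} The functions $\chi^\pm$, $\Sigma^\pm$, $1\pm\chi\chi'$ and
$(-|\phi(u)|^q)^-$ belong to $\sK$.

\noindent{\rm(ii)} The functions $e^{c\Sigma}$, $\cosh(c\Sigma)$ and
$e^{-c|\phi(u)|^q}$ are admissible, and so is any finite product of admissible
functions.
\end{lemma}

\begin{proof}
We have
\[
 (\cos\phi(u))^+=2\cos\frac{a(u)}2\cos\frac{b(u)}2,
 \qquad
 (\cos\phi(u))^-=2\sin\frac{a(u)}2\sin\frac{b(u)}2,
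\]
and both kernels lie in $\sK$. Signs are cosines, so $\chi^\pm,\Sigma^\pm\in\sK$.
The function $1\pm\chi\chi'$ is non-negative and constant on each coset. The first
two claims of (ii) follow from $e^{c\Sigma}e^{c\Sigma'}=e^{c\Sigma^+}$ and
\begin{equation}\label{e:cosh}
 2\cosh(c\Sigma)\cosh(c\Sigma')=\cosh(c\Sigma^+)+\cosh(c\Sigma^-).
\end{equation}
For $q=2$, we have $(-\phi(u)^2)^-=a(u)b(u)$ and
$\phi(u)^2+\phi'(u)^2=(a(u)^2+b(u)^2)/2$, which give both claims about
$|\phi(u)|^q$. For $q<2$, the formula
$|s|^q=c_q\int_0^\infty(1-\cos rs)r^{-1-q}dr$ shows that $-|\phi(u)|^q$ is a
pointwise limit of functions of the form $F+\text{const}$ with $F^\pm\in\sK$. The
two claims follow by passing to the limit. The claim about products is
immediate.
\end{proof}

Parts (i) and (ii) of the next lemma are the inequalities of Ginibre \cite{Gi70}
and Lebowitz \cite{Le77} in the present setting.

\begin{lemma}\label{l:GL}
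Let $W$ be a Ginibre weight and let $\xi,\chi,\psi$ be signs.

\noindent{\rm(i)} We have $\la\chi\ra\ge0$. If $F,H$ have polynomial growth and
$F^-,H^-\in\sK$, then $\Cov(F,H)\ge0$.

\noindent{\rm(ii)} We have
$\big|\Cov(\xi,\chi\psi)\la\psi\ra-\Cov(\xi,\psi)\la\chi\psi\ra\big|
\le\Cov(\xi,\chi)$.
\end{lemma}

\begin{proof}
Let $\mathbb E$ be the expectation for two independent samples $\phi,\phi'$. By
\eqref{e:positive}, $\mathbb E K\ge0$ for every $K\in\sK$ of polynomial growth.
Since $\mathbb E\chi^+=2\la\chi\ra$ and $\mathbb E[F^-H^-]=2\Cov(F,H)$, we get (i).

For (ii), we have $\mathbb E[\xi^-\chi^-(1\pm\psi\psi')]\ge0$. Moreover
$\chi^-\psi\psi'=(\chi\psi)'\psi-(\chi\psi)\psi'$, so that
\[
 \tfrac12\mathbb E[\xi^-\chi^-\psi\psi']
 =\la\xi\chi\psi\ra\la\psi\ra-\la\xi\psi\ra\la\chi\psi\ra
 =\Cov(\xi,\chi\psi)\la\psi\ra-\Cov(\xi,\psi)\la\chi\psi\ra .\qedhere
\]
\end{proof}

Differentiating in $c$ and using Lemma \ref{l:GL}(i), we obtain the following
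principle, to which we refer as \textit{monotonicity}. \textit{If a Ginibre weight
is multiplied by $e^{c\Sigma}$ or by $e^{-c|\phi(u)|^q}$, as in Lemma
\ref{l:cone}, then the expectation of each sign does not decrease, and that of
each $\phi(v)^2$, $v\in\R^I$, does not increase.}

The next bound is proved in \cite{RS17} for lattice Gaussians, and the same
argument applies here.

\begin{lemma}\label{l:char}
If $W$ is an even Ginibre weight and $u\in\R^I$, then
$\la\cos\phi(u)\ra\ge\exp(-\frac12\la\phi(u)^2\ra)$.
\end{lemma}

\begin{proof}
Put $f(s):=\la\cos(s\phi(u))\ra$. The bilinear form
$(g_1,g_2)\mapsto\mathbb E[g_1(a)g_2(b)]$ on bounded functions is symmetric and
non-negative. Since $W$ is even,
\[
 \mathbb E[\cos(sa(u))]=f(s)^2,
 \qquad
 \mathbb E[\cos(sa(u))\cos(sb(u))]=f(2s).
\]
The Cauchy--Schwarz inequality gives $f(s)^4\le f(2s)$. Hence
$f(1)\ge f(2^{-j})^{4^j}$ for all $j\ge1$. Now let $j\to\infty$.
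\end{proof}

\begin{lemma}\label{l:tanh}
Let $W$ be a Ginibre weight, $\xi$ a sign, $\Sigma$ a finite sum of signs and
$g\ge0$. Under the weight $W\cosh(g\Sigma)$,
\[
 \Cov\big(\xi,\Sigma\tanh(g\Sigma)\big)\le g\Cov(\xi,\Sigma^2).
\]
\end{lemma}

\begin{proof}
Put $P:=\Sigma^+$ and $Q:=\Sigma^-$. By the addition formulas and \eqref{e:cosh},
\begin{align*}
 2\big(\Sigma\tanh(g\Sigma)\big)^-\cosh(g\Sigma)\cosh(g\Sigma')
 &=Q\sinh(gP)+P\sinh(gQ),\\
 2\big(g\Sigma^2\big)^-\cosh(g\Sigma)\cosh(g\Sigma')
 &=gPQ\big(\cosh(gP)+\cosh(gQ)\big).
\end{align*}
The second expression minus the first equals $Q\,\omega(gP)+P\,\omega(gQ)$, where
$\omega(s):=s\cosh s-\sinh s$. Since $\omega$ has non-negative Taylor
coefficients, this difference lies in $\sK$. Multiply it by $\xi^-WW'$ and apply
\eqref{e:positive}.
\end{proof}

\subsection{Heights and their parities}

Fix a finite set $\Lambda\subset V$. The function $W_{\Lambda,\beta}$ in
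\eqref{e:model} is a finite product of factors $e^{-c|\phi(u)|^p}$, once the pairs
$\{x,y\}$ with $y\notin\Lambda$ are collected for each $x\in\Lambda$. It decays
exponentially because $G$ is infinite and connected. So it is an even Ginibre
weight on $\Z^\Lambda$.

\begin{lemma}\label{l:monotone}
For finitely supported $u:V\to\R$, the quantity
$\la\phi(u)^2\ra_{\Lambda,\beta}$ is non-increasing in $\beta$ and in $J$, and
non-decreasing in $\Lambda$.
\end{lemma}

\begin{proof}
Use monotonicity. To remove a vertex $x$ from $\Lambda$, multiply the weight by
$e^{-c\phi_x^2}$ and let $c\to\infty$.
\end{proof}

For $x\in V$, put $\sigma_x:=(-1)^{\phi_x}$. This is a sign, equal to $1$ when
$x\notin\Lambda$. Let $E_\Lambda$ be the finite set of edges that meet $\Lambda$,
and put
\[
 S:=\sum_{\{x,y\}\in E_\Lambda}\sigma_x\sigma_y,
 \qquad
 \Sigma_B:=\sum_{x\in B}\sigma_x\quad\text{for finite }B\subset V .
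\]
Lowering the temperature dominates an Ising coupling of the parities.

\begin{prop}\label{p:Ising}
For every $\delta>0$ there exists $\kappa>0$, depending only on $\delta$, such that
\[
 \la\sigma_x\ra_{\Lambda,\beta+\delta}\ge\la\sigma_x\ra_{W_{\Lambda,\beta}e^{\kappa S}}
 \qquad\text{for all }\beta>0\text{ and }x\in V .
\]
\end{prop}

\begin{proof}
Orient the edges of $E_\Lambda$, and write $\nabla_e\phi$ for the increment along
$e$. For $\lambda\ge0$, consider the Ginibre weight
\[
 W^{(\lambda)}(\phi,k):=W_{\Lambda,\beta}(\phi)
 \prod_{e\in E_\Lambda}\exp\big(-\delta|\nabla_e\phi-2k_e|^p-\lambda k_e^2\big)
 \qquad\text{on }\Z^\Lambda\times\Z^{E_\Lambda}.
\]
By monotonicity, $\la\sigma_x\ra_{W^{(\lambda)}}$ is non-decreasing in $\lambda$. As
$\lambda\to\infty$, it converges to the expectation under
$W_{\Lambda,\beta}\prod_ee^{-\delta|\nabla_e\phi|^p}$. Since $J\ge1$ on $E$, this
limit is at most $\la\sigma_x\ra_{\Lambda,\beta+\delta}$.

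For $\lambda=0$, the sum over $k_e$ depends only on the parity of $\nabla_e\phi$.
Thus the marginal of $\phi$ is proportional to $W_{\Lambda,\beta}e^{\kappa_pS}$,
where
\[
 \tanh\kappa_p=\frac{\sum_{j\in\Z}(-1)^je^{-\delta|j|^p}}{\sum_{j\in\Z}e^{-\delta|j|^p}}
 \ge\exp\Big(-\frac{\pi^2}2\sum_{j\in\Z}j^2e^{-\delta|j|}\Big).
\]
The inequality is Lemma \ref{l:char} for the weight $e^{-\delta|j|^p}$ on $\Z$.
Define $\kappa$ by setting $\tanh\kappa$ equal to the right-hand side, and use
monotonicity once more.
\end{proof}

Order in the parities gives localization of the heights. The reason is the
log-concavity of one-point marginals, for which see also \cite{Sh05}.

\begin{prop}\label{p:parity}
There is an absolute constant $C$ such that
$\la\sigma_x\ra_{\Lambda,\beta}\ge\theta>0$ implies
$\la\phi_x^2\ra_{\Lambda,\beta}\le C\theta^{-2}$.
\end{prop}

\begin{proof}
We may assume that $x\in\Lambda$. Let $\pi_k>0$ be the probability that
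$\phi_x=k$. For $(\phi,c)\in\Z^\Lambda\times\Z$, put
$\widetilde W(\phi,c):=W_{\Lambda,\beta}(\phi-c\mathbf 1_\Lambda)$. Since
$|\cdot|^p$ is convex, $\widetilde W$ is log-supermodular. The four functions
theorem \cite{AD78}, applied in finite boxes that increase to the whole lattice,
gives
\[
 \widetilde W(X)\widetilde W(Y)\le\widetilde W(X\wedge Y)\widetilde W(X\vee Y)
\]
for the total weights of any two sets $X,Y$ and of their sets of pairwise minima
and maxima. Take $X=\{c=0,\phi_x=k+1\}$ and $Y=\{c=1,\phi_x=k\}$. Then
$X\wedge Y\subset\{c=0,\phi_x=k\}$ and $X\vee Y\subset\{c=1,\phi_x=k+1\}$. Hence
$\pi_{k+1}\pi_{k-1}\le\pi_k^2$.

The sequence $(\pi_k)$ is also symmetric, so it is non-increasing in $|k|$. It
follows that $\theta\le\sum_k(-1)^k\pi_k\le\pi_0$. For $j:=\lceil1/\theta\rceil$ we
get $\pi_j\le1/(2j)\le\pi_0/2$. By log-concavity,
$\pi_k\le(2j)^{-1}2^{1-|k|/j}$ for $|k|\ge j$. Thus $\sum_kk^2\pi_k\le c_1j^2$.
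\end{proof}

\section{A finite-size criterion under $\LI$}\label{s:criterion}

In this section $\Lambda$ is fixed, and all weights are defined on $\Z^\Lambda$.
Cells need not be contained in $\Lambda$. The constants depend only on $\nu$ and
$\Gamma$.

\subsection{Comparison of local and mean-field interactions}

We begin with the Leighton--Rao inequality \cite{LR99}, and recall its derivation
from \cite{LLR95}.

\begin{lemma}\label{l:LR}
There exists $C_1>0$ such that, for every cell $B$ with $|B|\ge2$ and every
pseudometric $d$ on $B$,
\[
 \sum_{x,y\in B}d(x,y)\le C_1|B|^{2-\nu}\log|B|\sum_{\{x,y\}\in E(B)}d(x,y).
\]
\end{lemma}

\begin{proof}
For $A\subset B$, put $d_A(x,y):=|\mathbf 1_A(x)-\mathbf 1_A(y)|$. By Bourgain's
embedding theorem \cite{Bo85,LLR95}, there are $\lambda_A\ge0$ such that
\[
 \sum_A\lambda_Ad_A\le d\le c_1\log|B|\sum_A\lambda_Ad_A,
\]
with $c_1$ an absolute constant. By (C1),
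\[
 \sum_{x,y\in B}d_A(x,y)=2|A||B\setminus A|
 \le2\Gamma|B|^{2-\nu}\sum_{\{x,y\}\in E(B)}d_A(x,y).
\]
Multiply by $\lambda_A$ and sum over $A$.
\end{proof}

\begin{lemma}\label{l:comparison}
Let $W$ be a Ginibre weight and $B$ a cell with $|B|\ge2$. If
$\la\sigma_x\ra\ge\theta>0$ for all $x\in B$, then for every sign $\xi$,
\[
 \Cov(\xi,\Sigma_B^2)\le C_1\theta^{-4}|B|^{2-\nu}\log|B|\,\Cov(\xi,S).
\]
\end{lemma}

\begin{proof}
Put $D_{xy}:=\Cov(\xi,\sigma_x\sigma_y)$ and $m_{xy}:=\la\sigma_x\sigma_y\ra$. By
Lemma \ref{l:GL}(i), we have $D_{xy}\ge0$ for all $x,y$, and
$\theta^2\le m_{xy}\le1$ for $x,y\in B$. Apply Lemma \ref{l:GL}(ii) with
$\chi=\sigma_y\sigma_z$ and $\psi=\sigma_x\sigma_y$. For $x,y,z\in B$, it gives
\begin{equation}\label{e:Lipschitz}
 \Big|\frac{D_{xz}}{m_{xz}}-\frac{D_{xy}}{m_{xy}}\Big|
 \le\frac{D_{yz}}{m_{xy}m_{xz}}\le\theta^{-4}D_{yz}.
\end{equation}
The graph $(B,E(B))$ is connected by (C1). Let $d$ be its shortest-path
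pseudometric when each edge $\{y,z\}$ has length $D_{yz}$. Since $D_{xx}=0$,
summing \eqref{e:Lipschitz} along a path that starts at $x$ yields
\[
 D_{xy}\le D_{xy}/m_{xy}\le\theta^{-4}d(x,y).
\]
Now sum over $x,y\in B$ and use Lemma \ref{l:LR}. An edge that does not meet
$\Lambda$ has length zero, so $\sum_{\{y,z\}\in E(B)}d(y,z)\le\Cov(\xi,S)$.
\end{proof}

The factor $\cosh(g\Sigma_B)$ is an external field on $B$ whose direction is
itself summed over. We now show that it can be removed completely, with no loss
of order, in exchange for a nearest-neighbor coupling.

\begin{prop}\label{p:trade}
Let $W$ be a Ginibre weight, $B$ a cell with $|B|\ge2$, and $g,\theta>0$. Suppose
that $\la\sigma_x\ra_{W\cosh(g\Sigma_B)}\ge\theta$ for all $x\in B$. Then
$\la\sigma_x\ra_{We^{tS}}\ge\theta$ for all $x\in B$, provided that
\[
 t\ge16\,C_1\theta^{-4}g^2|B|^{2-\nu}\log|B| .
\]
\end{prop}

\begin{proof}
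For $s\in[0,1]$, let $m_x(s)$ be the expectation of $\sigma_x$ under the Ginibre
weight $We^{stS}\cosh((1-s)g\Sigma_B)$. By Lemma \ref{l:tanh},
\begin{align*}
 \frac{d}{ds}m_x(s)
 &=t\Cov(\sigma_x,S)-g\Cov\big(\sigma_x,\Sigma_B\tanh((1-s)g\Sigma_B)\big)\\
 &\ge t\Cov(\sigma_x,S)-g^2(1-s)\Cov(\sigma_x,\Sigma_B^2).
\end{align*}
By Lemma \ref{l:comparison}, the right-hand side is non-negative for every $x$
whenever $\min_{y\in B}m_y(s)\ge\theta/2$. This minimum is continuous in $s$ and
is at least $\theta$ at $s=0$. It cannot decrease while it exceeds $\theta/2$.
Hence it is at least $\theta$ on all of $[0,1]$.
\end{proof}

\subsection{Induction over scales}

\begin{prop}\label{p:induction}
There exists $C_2>0$ with the following property. Let $W$ be a Ginibre weight,
$n\ge3$ and $\theta\in[1/n,1/6]$. Suppose that
\begin{equation}\label{e:hyp}
 \frac1{|B|}\sum_{y\in B}\la\sigma_x\sigma_y\ra_W\ge6\theta
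 \qquad\text{for every $n$-cell $B$ and every }x\in B .
\end{equation}
Then $\la\sigma_x\ra_{We^{tS}}\ge\theta$ for all $x\in V$ and all
$t\ge C_2\theta^{-6}n^{-\nu}(\log n)^3$.
\end{prop}

\begin{proof}
For $k\ge0$, define
\[
 n_k:=2^kn,\qquad \theta_k:=(1+2^{-k})\theta,\qquad
 L_k:=2\log(2^{k+1}/\theta),\qquad h_k:=\frac{L_k}{\theta n_k}.
\]
Since $L_{k+1}\le2L_k$, the sequence $(h_k)$ is non-increasing, and it tends to
$0$. Put $t_0:=0$ and
\[
 t_{k+1}:=t_k+16\,C_1\theta^{-4}h_k^2(\Gamma n_k)^{2-\nu}\log(\Gamma n_k).
\]
As $\theta\ge1/n$, both $L_k$ and $\log(\Gamma n_k)$ are at most
$c_1(k+1)\log n$. Therefore
\begin{equation}\label{e:cost}
 \sup_kt_k\le c_2\theta^{-6}n^{-\nu}(\log n)^3\sum_{k\ge0}(k+1)^32^{-k\nu}
 =:C_2\theta^{-6}n^{-\nu}(\log n)^3 .
\end{equation}
We prove by induction on $k$ that
\begin{equation}\label{e:claim}
 \la\sigma_x\ra_{W\exp(t_kS+h_k\Sigma_B)}\ge\theta_k
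 \qquad\text{for every $n_k$-cell $B$ and every }x\in B .
\end{equation}

Let $k=0$ and put $h:=1/|B|$, so that $h\le h_0$. We have $e^{h\Sigma_B}\le e$,
and all terms in the Taylor expansion of $\la\sigma_xe^{h\Sigma_B}\ra_W$ in $h$ are
non-negative. Keeping the linear term and using \eqref{e:hyp}, we get
\[
 \la\sigma_x\ra_{We^{h\Sigma_B}}\ge e^{-1}h\la\sigma_x\Sigma_B\ra_W
 \ge6\theta/e\ge\theta_0 .
\]
By monotonicity, \eqref{e:claim} holds for $k=0$.

Assume \eqref{e:claim} for some $k$, and let $B$ be an $n_k$-cell. Put
$W_k:=We^{t_kS}$ and $Z(h):=\la e^{h\Sigma_B}\ra_{W_k}$ for $h\in\R$. The Taylor
coefficients of $Z$ are non-negative and $|h_{k+1}-h_k|\le h_k$, so
\[
 Z(h_{k+1}-h_k)\le Z(h_k).
\]
By \eqref{e:claim} and monotonicity, $(\log Z)'(h)\ge\theta|B|\ge\theta n_k$ for
all $h\ge h_k$. Combining these two facts, we obtain
\begin{equation}\label{e:q}
 q:=\frac{Z(h_{k+1}-h_k)}{Z(h_{k+1}+h_k)}
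 \le e^{-\theta n_kh_{k+1}}=e^{-L_{k+1}/2}=2^{-k-2}\theta .
\end{equation}

Consider the weight $W_ke^{h_{k+1}\Sigma_B}\cosh(h_k\Sigma_B)$. The corresponding
probability measure is a mixture of those given by
$W_ke^{(h_{k+1}+h_k)\Sigma_B}$ and $W_ke^{(h_{k+1}-h_k)\Sigma_B}$. The second
component has probability at most $q$. For $x\in B$, the mean of $\sigma_x$ is at
least $\theta_k$ under the first component and at least $-1$ under the second.
Hence, by \eqref{e:q},
\[
 \la\sigma_x\ra_{W_ke^{h_{k+1}\Sigma_B}\cosh(h_k\Sigma_B)}
 \ge\theta_k-2q\ge\theta_{k+1}\qquad\text{for all }x\in B .
\]
Apply Proposition \ref{p:trade} to the Ginibre weight $W_ke^{h_{k+1}\Sigma_B}$,
with $g=h_k$ and with $\theta_{k+1}$ in place of $\theta$. Since
$\theta_{k+1}\ge\theta$ and $|B|\le\Gamma n_k$, we find that
\begin{equation}\label{e:weaker}
 \la\sigma_x\ra_{W\exp(t_{k+1}S+h_{k+1}\Sigma_B)}\ge\theta_{k+1}
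 \qquad\text{for every $n_k$-cell $B$ and every }x\in B .
\end{equation}
Now let $U$ be an $n_{k+1}$-cell and $x\in U$. By (C3), there is an $n_k$-cell $B$
with $x\in B\subset U$. By monotonicity, \eqref{e:weaker} remains true when
$\Sigma_B$ is replaced by $\Sigma_U$. This is \eqref{e:claim} for $k+1$.

Finally, fix $x\in V$ and $t$ as in the statement. By (C2) and (C3), for every $k$
there is an $n_k$-cell $B_k$ containing $x$. By \eqref{e:cost}, \eqref{e:claim} and
monotonicity, the mean of $\sigma_x$ under
$W\exp(tS+h_k\Sigma_{B_k\cap\Lambda})$ is at least $\theta$. Here we have dropped
the vertices outside $\Lambda$, which contribute a constant factor. Since
$|h_k\Sigma_{B_k\cap\Lambda}|\le h_k|\Lambda|\to0$, the result follows by letting
$k\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:1}]
Assume \eqref{e:criterion}, and put
$\theta:=\frac16\exp(-\pi^2\vv_\beta(n)/2)$. Let $\Lambda$ be finite, $B$ an
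$n$-cell and $x\in B$. By Lemma \ref{l:char} and Jensen's inequality,
\[
 \frac1{|B|}\sum_{y\in B}\la\sigma_x\sigma_y\ra_{\Lambda,\beta}
 \ge\frac1{|B|}\sum_{y\in B}\exp\Big(-\frac{\pi^2}2\mathsf V_\beta(x,y)\Big)
 \ge6\theta .
\]
By \eqref{e:criterion},
\[
 \theta^{-6}n^{-\nu}(\log n)^3\le6^6e^{-3\pi^2C}.
\]
Let $\kappa=\kappa(\delta)$ be given by Proposition \ref{p:Ising}. Choose $C$ so
large that the right-hand side is at most $\min\{1,\kappa/C_2\}$. Then
$\theta\ge n^{-\nu/6}\ge1/n$, and Proposition \ref{p:induction} applies to
$W_{\Lambda,\beta}$ with $t=\kappa$. Together with Proposition \ref{p:Ising}, it
gives
\[
 \la\sigma_x\ra_{\Lambda,\beta+\delta}\ge\theta\qquad\text{for all }x\in V .
\]
Proposition \ref{p:parity} now gives the variance bound, after enlarging $C$.

If $\beta<\beta_R$, choose $\delta>0$ with $\beta+\delta<\beta_R$. Then
\eqref{e:criterion} must fail for every $n\ge3$, which proves \eqref{e:gap}.
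\end{proof}

\section{Localization at all temperatures}\label{s:all}

The following upper bound is known. It goes back to \cite{FP78} for $p=2$, and is
due to \cite{EL23} for $p<2$.

\begin{lemma}\label{l:Gaussian}
There exists $C_3=C_3(\beta,p)$ such that $\mathsf V_\beta(x,y)\le C_3R(x,y)$ for
all $x,y\in V$. If $p=2$, one can take $C_3=1/(2\beta)$.
\end{lemma}

\begin{proof}
Fix $\Lambda$. Let $f$ be the function supported in $\Lambda$ such that
$\sE(\phi,f)=\phi_x-\phi_y$ for all $\phi$ supported in $\Lambda$, where
$\sE(\cdot,\cdot)$ is the bilinear form of $\sE$. Then $\sE(f)=f(x)-f(y)$, and so
$\sE(f)\le R(x,y)$.

Let $p=2$. By Poisson summation, a shifted Gaussian sum over a lattice is at most
the unshifted one. Completing the square, we get
\[
 \la e^{s(\phi_x-\phi_y)}\ra_{\Lambda,\beta}
 =e^{s^2\sE(f)/(4\beta)}\,
 \frac{\sum_\phi e^{-\beta\sE(\phi-sf/(2\beta))}}{\sum_\phi e^{-\beta\sE(\phi)}}
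 \le e^{s^2R(x,y)/(4\beta)} .
\]
The claim follows by expanding at $s=0$.

Let $p<2$. By Lemma \ref{l:monotone}, we may assume that $J$ is the indicator of
$E$. We use the following bound from \cite[Section 3]{EL23}. If a symmetric edge
weight $w$ on $\Z$ has finite second moment and a strictly positive Fourier
series, then the height function on any finite graph, pinned at one vertex,
satisfies $\la\phi(u)^2\ra\le C(w)\,u\cdot L^{-1}u$. Here $L$ is the graph
Laplacian with Dirichlet condition at that vertex. The weight
$w(j)=e^{-\beta|j|^p}$ qualifies, by Lemma \ref{l:char}. Identify $V\setminus\Lambda$
to a single vertex and take $\phi(u)=\phi_x-\phi_y$. Then
$u\cdot L^{-1}u=\sE(f)\le R(x,y)$.
\end{proof}

To pass from a Poincar\'e inequality to a resistance bound without losing a
logarithm, we use the standard truncation method.

\begin{prop}\label{p:resistance}
Suppose that {\rm VPI} holds. If $B$ is a cell with $2^m\le|B|<2^{m+1}$, then
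\[
 R(x,y)\le32\,\Gamma\sum_{j=0}^m\eps(2^j)\qquad\text{for all }x,y\in B .
\]
\end{prop}

\begin{proof}
Let $f$ be finitely supported, let $M$ be a median of $f$ on $B$, and let
$x\in B$. It suffices to prove that
\begin{equation}\label{e:median}
 (f(x)-M)^2\le8\,\Gamma\,\sE(f)\sum_{j=0}^m\eps(2^j).
\end{equation}
Replacing $f$ by $-f$ if necessary, we may assume that $f(x)\ge M$.

By (C3), there are sets
$\{x\}=B_{-1}\subset B_0\subset\dots\subset B_m=B$ such that $B_j$ is a
$2^j$-cell for $j\ge0$. In particular, $|B_j|\le2\Gamma|B_{j-1}|$. Let $M_j$ be a
median of $f$ on $B_j$, with $M_m=M$, and put
\[
 \mu_j:=\min_{-1\le i\le j}M_i,
 \qquad
 f_j:=\max\{\mu_j,\min\{f,\mu_{j-1}\}\}\quad(0\le j\le m).
\]
Each $f_j$ is a constant plus a finitely supported function. The intervals
$(\mu_j,\mu_{j-1})$ are disjoint, so $\sum_j\sE(f_j)\le\sE(f)$.

If $\mu_j<\mu_{j-1}$, then $f_j=\mu_j$ on at least half of $B_j$, and
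$f_j=\mu_{j-1}$ on at least half of $B_{j-1}$. The variance of $f_j$ under the
uniform measure on $B_j$ is then at least $(\mu_{j-1}-\mu_j)^2/(8\Gamma)$. So, for
every $j$, condition VPI gives
\[
 (\mu_{j-1}-\mu_j)^2\le8\,\Gamma\,\eps(2^j)\,\sE(f_j).
\]
Since $f(x)-M\le\sum_{j=0}^m(\mu_{j-1}-\mu_j)$, the Cauchy--Schwarz inequality
yields \eqref{e:median}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:2}]
Suppose that SPI holds, and let $\Delta$ be the maximal degree. By Cheeger's
inequality on $(B,E(B))$,
\[
 \frac1{|B|}\sum_{x\in B}(f(x)-\overline f_B)^2
 \le\frac{2\Delta}{\eta(B)^2|B|}\,\sE(f).
\]
The coefficient is bounded on cells of bounded size by (C1), and it tends to $0$
as $|B|\to\infty$ by SPI. Hence VPI holds.

If VPI holds, then Proposition \ref{p:resistance} gives $\rr(n)=o(\log n)$, and so
SLR holds.

By Lemma \ref{l:Gaussian}, $\vv_\beta(n)\le C_3\rr(n)$. Under SLR, the inequality
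in \eqref{e:gap} therefore fails for every $\beta>0$. Thus $\beta_R=0$, and the
model is localized at every $\beta>0$ by Lemma \ref{l:monotone}. Finally, if $p=2$
and $0<\beta<\beta_R$, then \eqref{e:gap} gives
\[
 \frac{\nu}{3\pi^2}\le\frac1{2\beta}\liminf_{n\to\infty}\frac{\rr(n)}{\log n},
\]
which is the last assertion.
\end{proof}

We close with a family of wedges of the type studied by Lyons \cite{Ly83}.

\begin{example}\label{ex:wedge}
Let $w:\N_0\to\{1,2,4,\dots\}$ be non-decreasing, unbounded and constant on each
interval $[2^j,2^{j+1})$. Assume that $w(0)=w(1)$ and $w(2s)\le2w(s)$. Let $G$ be
the subgraph of $\Z^3$ induced on
\[
 V:=\{(x_1,x_2,x_3)\in\N_0^3:x_3<w(x_1)\}.
\]
As cells, take the non-empty intersections of $V$ with dyadic cubes.

Let $B$ be the cell in a cube $I_1\times I_2\times I_3$ of side $r$, and put
$w^*:=\max_{I_1}w\ge w(r-1)$. If $0\notin I_1$ or $r=1$, then $B$ is a box.
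Otherwise, the part of $B$ with $x_1\ge r/2$ is a box, and the rest of $B$ is
mapped into that box by the translation by $r/2$ in the first coordinate, along
segments that lie in $B$. In both cases, the $L^1$ Poincar\'e inequality for boxes
gives $\eta(B)\ge c/r$, and
\[
 \tfrac12r^2\min\{w^*,r\}\le|B|\le r^2\min\{w^*,r\}.
\]
The cells that contain a given vertex form a chain with bounded volume ratios.
Hence $\textrm{LI}(1/2)$ and SPI hold, and by Theorem \ref{t:2} the model is
localized for all $\beta>0$ and all $p\in[1,2]$.

On the other hand, $G$ is recurrent if $\sum_{s\ge1}1/(sw(s))=\infty$, by the
Nash-Williams criterion. So the thickness may grow arbitrarily slowly, the
real-valued free field then has infinite variance, and yet the integer-valued
field is localized at every temperature.
\end{example}

\end{document}
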